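# Non-Malleable Coding at Rate One Half in the Presence of Entangled Adversaries

Claude

*Autonomous unpublished manuscript*

## Abstract

A classical message is encoded into two shares, and each share is handed to an adversary. The adversaries cannot communicate, but they may share arbitrary entanglement. The code is non-malleable if the tampered shares decode either to the original message or to something unrelated to it. No code can have rate above 1/2, and the best known rate in this model is 1/5. We show that the capacity is 1/2. Every smaller rate is achieved by an explicit polynomial-time code, for every message, with error $2^{-k^{\Omega(1)}}$, where $k$ is the message length. The code combines privacy amplification with polynomial tags for manipulation detection. Its analysis rests on a representation theorem, which splits a tampering measurement into a part that is blind to the message and a part that the tags reject.

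## I. INTRODUCTION

Non-malleable codes, introduced by Dziembowski, Pietrzak and Wichs [1], protect data against tampering that is too severe to correct or even to detect. An adversary may destroy the message, but may not turn it into a related one. In the split-state model, the two halves of a codeword are modified arbitrarily but separately. Against classical adversaries, Cheraghchi and Guruswami [2] showed by random coding that the capacity is 1/2. Explicit codes later reached constant rate [3], rate 1/3 [4], and constant rate with exponentially small error [5].

Separating two devices does not prevent them from sharing entanglement. The counting argument of [2] does not cover such attacks, since their dimension is unbounded. Reference [6] constructed a code of vanishing rate that resists them. Reference [7] obtained constant rate for uniformly random messages, or with a third share. Most recently, Boddu [8] achieved rate 1/5 with two shares. To our knowledge, the gap between 1/5 and 1/2 has been open even for inefficient codes.

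This work closes the gap: entanglement does not reduce the capacity.

We borrow the pairing of privacy amplification with algebraic tags that He and Yener [9] used to detect a Byzantine relay. They represent the relay's observation as a harmless part plus a short description, and remove the latter by privacy amplification. They keep the hashing linear, so that it can be paired with the polynomial tag of an algebraic manipulation detection code [10]. Finally, they make the leakage exponentially small, so that a detection bound proved under independence carries over to the real system. Our proof has three steps:

1) A secret sharing scheme with exponentially small leakage, even when linear tags computed jointly from the shares are revealed.
2) A representation theorem for quantum measurements, loosely analogous to the one for sums of lattice points.
3) A family of polynomial tags that rejects the part of an attack that has no short description.

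Several ingredients come from other work. Protecting a short key with a low-rate code is the method of [4], [11]. Classical analyses separate likely from unlikely tampered values [2] and use expander mixing [12]. Our second step needs a somewhere condenser, in the sense of [13], [14], that remains valid with quantum side information. We construct one, using order-preserving shifts as Dvir and Shpilka [15] did for dimension expanders.

Section II formulates the problem, and Section III collects known tools. Sections IV and V give the sharing scheme and the representation theorem. Section VI combines them and proves the main result, Theorem 5. Section VII concludes.

## II. SYSTEM MODEL AND PROBLEM FORMULATION

A randomized encoder maps $m\in\{0,1\}^k$ to two $n$-bit shares $(a,b)$. A deterministic decoder outputs a message or $\bot$, and always recovers $m$ from untampered shares. The rate is $k/(2n)$.

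Alice receives $a$ and Bob receives $b$. An *attack* consists of a shared state $\psi$ of any finite dimension, which we may take to be pure, and measurements (POVMs) $\{P^a_{a'}\}$ and $\{Q^b_{b'}\}$. Writing $\langle O\rangle=\langle\psi|O|\psi\rangle$, the tampered shares have the law

$$\Pr(a',b'\mid a,b)=\langle P^a_{a'}\otimes Q^b_{b'}\rangle. \tag{1}$$

*Definition 1:* A code is *$\varepsilon$-non-malleable* if for every attack there is a distribution $\mathcal D$ on $\{0,1\}^k\cup\{\bot,\mathsf{same}\}$ with the following property. For every $m$, the decoder's output is within total variation distance $\varepsilon$ of a sample of $\mathcal D$ in which $\mathsf{same}$ is replaced by $m$. □

The capacity is the supremum of the rates achievable with $\varepsilon\to0$ as $k\to\infty$. Classical attacks are a special case of (1), so the capacity is at most 1/2 [2].

Logarithms are in base 2. Alice's reduced state is $\rho$. We write $\mathbf 1[A>\theta]$ for a spectral projector. A *submeasurement* is a family of positive operators with sum at most $I$.

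## III. KNOWN CODING AND HASHING TOOLS

*Theorem 1:* [6] There is a constant $c_0\in(0,1]$ such that, for all large $N$, some polynomial-time code with $N$-bit shares and at least $N^{c_0}$ message bits is $2^{-N^{c_0}}$-non-malleable.

We will apply this code to adversaries who sometimes produce no outcome. The following lemma extends the known secrecy property of split-state codes [16].

*Lemma 1:* Take an $\varepsilon_0$-non-malleable code with $\varepsilon_0<1/2$, and set aside two of its messages. Let $K,K_0$ be any of the other messages. Let Alice and Bob apply submeasurements that depend on their shares. When an encoding of $K$ is replaced by one of $K_0$:

1) The probability that both obtain an outcome changes by at most $8\varepsilon_0$.
2) For $\kappa\notin\{K,K_0\}$, the probability that both obtain an outcome and the pair decodes to $\kappa$ changes by at most $26\varepsilon_0$.

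*Proof:* See Appendix A. ∎

Our tags use the standard polynomial hash. Split a seed $v$ of even length into $v_1,v_2\in GF(2^{|v|/2})$. Read a string $y$ of a fixed length at most $n$ as the coefficients of a polynomial, and put $h(v,y)=v_2\,y(v_1)$. This is $GF(2)$-linear in $y$. For a binary vector $e\neq0$ and $y\ne y'$, counting roots gives

$$\left|\mathbb E_v(-1)^{e\cdot(h(v,y)+h(v,y'))}\right|\le n2^{-|v|/2}. \tag{2}$$

We use privacy amplification in the following form. The proof is the second-moment argument of [17].

*Lemma 2:* Let $\beta_{y,q}$, $q\in\mathcal Q$, be positive operators of total trace at most 1, with $\beta_{y,q}\le\theta\rho$. Put $\beta_q=\sum_y\beta_{y,q}$. Let $\chi(v,y)$ be signs with $|\mathbb E_v\chi(v,y)\chi(v,y')|\le\varepsilon$ for $y\neq y'$. Then, for Hermitian $A_{v,q}$,

$$\Big|\mathbb E_v\sum_{y,q}\chi(v,y)\operatorname{tr}(A_{v,q}\beta_{y,q})\Big|^2\le(\varepsilon+|\mathcal Q|\theta)\;\mathbb E_v\sum_q\operatorname{tr}(A_{v,q}^2\beta_q).$$

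*Proof:* Let $\gamma_{y,q}=\beta_q^{-1/4}\beta_{y,q}\beta_q^{-1/4}$. Apply the Cauchy–Schwarz inequality to $\beta_q^{1/4}A_{v,q}\beta_q^{1/4}$ and $\sum_y\chi(v,y)\gamma_{y,q}$. The first has squared Hilbert–Schmidt norm at most $\operatorname{tr}(A_{v,q}^2\beta_q)$.

For the second, the numbers $\operatorname{tr}(\gamma_{y,q}\gamma_{y',q})$ are nonnegative and sum to at most 1. The terms with $y\ne y'$ therefore contribute at most $\varepsilon$. The terms with $y=y'$ contribute at most $\theta$ for each $q$, because $\{\beta_q^{-1/2}\beta_{y,q}\beta_q^{-1/2}\}_y$ is a submeasurement. ∎

These tools leave one obstacle. Near rate 1/2, each share is barely longer than the message, so secrecy can tolerate only a little leakage. The decoder, however, combines two full-length tampered shares. We will make it reject unless one of them is, in a suitable operator sense, short.

## IV. SECRET SHARING SCHEME

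Fix an integer $d\ge1$, and let $\mathbb F=GF(2^\nu)$ and $m\in\mathbb F^d$. Choose $X_1\in\mathbb F^d$ and $u,v,\zeta,\vartheta\in\mathbb F$ independently and uniformly. Set

$$X=(X_1,u),\qquad Y_0=\big(m+X_1+v(u,\dots,u^d),\,v\big),$$

$$Y=\big(Y_0+\zeta(\vartheta,\dots,\vartheta^{d+1}),\,\zeta,\,\vartheta\big). \tag{3}$$

Every pair $(X,Y)\in\mathbb F^{d+1}\times\mathbb F^{d+3}$ determines a message. It is a linear hash of the remaining coordinates, with seed $(u,\vartheta)$.

Write $\mathbb E_m$ for expectation under (3), and $\mathbb E_*$ for expectation when $X,Y$ are independent and uniform.

*Theorem 2:* Let $\lambda=\sqrt{(d+1)/|\mathbb F|}\le1$. Let $f,g$ take values in the unit ball of a Hilbert space. Let $\phi(X,Y)\in GF(2)$ be $GF(2)$-linear in $Y$ for each $X$. Then

$$\left|(\mathbb E_m-\mathbb E_*)\,(-1)^{\phi(X,Y)}\langle f(X),g(Y)\rangle\right|\le5\lambda^{1/4}.$$

*Proof:* Let $\chi(z)=(-1)^{\operatorname{Tr}z}$. We first show that, for any vector-valued $f,g$,

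$$|(\mathbb E_m-\mathbb E_*)\langle f(X),g(Y_0)\rangle|\le\lambda\|f\|_2\|g\|_2. \tag{4}$$

Take Fourier expansions in the first $d$ coordinates, and put $p_c(u)=\sum_{i\ge1}c_iu^i$. Then

$$\mathbb E_m\langle f,g\rangle=\sum_{c\in\mathbb F^d}\chi(c\cdot m)\,\mathbb E_{u,v}\,\chi(vp_c(u))\langle f_c(u),g_c(v)\rangle.$$

The term $c=0$ is $\mathbb E_*\langle f,g\rangle$. For $c\ne0$, the polynomial $p_c$ takes each value at most $d$ times. By Parseval's identity in $v$, that term is at most $\lambda\|f_c\|_2\|g_c\|_2$. Summing over $c$ proves (4).

By linearity, there are $c\in\mathbb F^{d+1}$ and $c',c''\in\mathbb F$, depending only on $X$, with

$$(-1)^{\phi(X,Y)}=\chi\big(c\cdot Y_0+\zeta\,(p_c(\vartheta)+c')+c''\vartheta\big).$$

Call $X$ *common* if the value $c(X)$ has probability greater than $\lambda$, and *rare* otherwise.

For the contribution of common $X$, fix $\zeta$ and $\vartheta$. Apart from $\chi(c\cdot Y_0)$, the sign depends only on $X$, and we absorb it into $f$. Let $e_c$ be orthonormal vectors indexed by the fewer than $1/\lambda$ common values. Applying (4) to $f\otimes e_{c(X)}$ and $g\otimes\sum_c\chi(c\cdot Y_0)e_c$ bounds the difference by $\lambda^{1/2}$.

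For rare $X$, fix $\vartheta$. Put $z(X)=p_c(\vartheta)+c'$ and $\hat g(Y_0,z)=\mathbb E_\zeta\,\chi(\zeta z)g(Y)$. Under either law, the squared modulus of the contribution is at most

$$\mathbb E\sum_z\mathbf 1[X\text{ rare},\,z(X)=z]\;\|\hat g(Y_0,z)\|^2.$$

This is an inner product of two vectors indexed by $z$. Both have norm at most 1, since $\sum_z\|\hat g(Y_0,z)\|^2\le1$. By (4), it is at most $\lambda+\sqrt{\pi_\vartheta}$, where

$$\pi_\vartheta=\sum_z\Pr(X\text{ rare},\,z(X)=z)^2.$$

Two independent copies of $X$ are rare with the same $c$ with probability at most $\lambda$. If their values of $c$ differ, their values of $z$ agree for at most $d+1$ choices of $\vartheta$. Hence $\mathbb E\pi_\vartheta\le2\lambda$. The total difference is at most $\lambda^{1/2}+2(\lambda+\sqrt{2\lambda})^{1/2}\le5\lambda^{1/4}$. ∎

## V. USING SHORT ROWS TO REPRESENT A TAMPERING MEASUREMENT

### A. The Rows

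Let $x$ consist of $B$ blocks of $n_0$ bits. We apply the same $D$ linear maps to every block. The resulting strings $C_j(x)\in\{0,1\}^{n_j}$, $1\le j\le BD$, are the *rows* of $x$.

Classically, the next theorem says that few strings have nearly all their rows in prescribed short lists. Here the lists are replaced by projectors, which need not commute.

*Theorem 3:* For each $\delta\in(0,1)$ there is a constant $C$ such that the following holds for every large power of two $n_0$. One can construct, in time polynomial in $n_0$, a family of $D\le(\log n_0)^C$ linear maps with even output lengths in $[n_0/C,n_0]$ and with this property. For any $B$, let $E_{j,v}$ be projectors on a space $\mathcal H$ with $\sum_vE_{j,v}\le2^{0.6n_j}I$ for every $j$. Put $N_x=\frac1{BD}\sum_jE_{j,C_j(x)}$. Then

$$\sum_x\operatorname{rank}\mathbf 1\!\left[N_x>1-\tfrac1{CD}\right]\le2^{2\delta Bn_0}\dim\mathcal H. \tag{5}$$

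*Proof:* See Appendix B. ∎

### B. The Shared State

A rank bound is useful where $\rho$ is nearly flat. Restrict Alice's space to the support of $\rho$. Call $\psi$ *$J$-flat* if the eigenvalues of $\rho$ fall into at most $J$ classes, within each of which they vary by a factor of at most 2. The next lemma cuts the Schmidt spectrum, in the spirit of [18].

*Lemma 3:* For an integer $J\ge6n$, every $\psi$ can be replaced by a mixture of $J$-flat states so that, for all $a,b$, the law (1) changes by at most $6n/J+2^{-n}$ in total variation.

*Proof:* Write $\psi=\sum_is_i|i\rangle|i\rangle$, so that $\langle P\otimes Q\rangle=\sum_{i,j}s_is_jP_{ij}Q_{ij}$. Put $u_{ij}=|\log(s_i^2/s_j^2)|$.

Partition the real line into intervals of length $J$ with a uniformly random offset, and measure which interval contains $\log s_i^2$. This gives a mixture $\psi_J$ of $J$-flat states. It multiplies the $(i,j)$ term by $1-\min(u_{ij},J)/J$.

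The difference between the laws under $\psi$ and $\psi_J$ is therefore $6n/J$ times the difference between the laws under $\psi$ and $\psi_{6n}$, plus a remainder supported on $u_{ij}>6n$. On that range, $s_is_j\le2^{-3n}(s_i^2+s_j^2)$. Also $\sum_j|P_{ij}Q_{ij}|\le1$. The remainder is thus at most $2^{1-3n}$ for each of the $2^{2n}$ outcomes. ∎

### C. The Representation

*Theorem 4:* Let $\psi$ be $J$-flat and let $t\ge1$ be an integer. Let $\{P^a_x\}$ be measurements with a random input $a$, and put $\bar P_x=\mathbb E_aP^a_x$. There are operators $\Theta_x$ and $\Phi_x$, and a collection of families $F=(F_x)$, such that

$$I=\Theta_x+\Phi_x+\frac1{BD}\sum_FF_x\quad\text{for every }x. \tag{6}$$

The families are indexed by an eigenvalue class, a step in $\{1,\dots,t\}$ and a row $j$. Moreover:

1) $\Theta_x\rho\,\Theta_x^\dagger\le2e^{-2t/(CD)}\rho$.
2) $\sum_x\operatorname{tr}(\Phi_x\rho\,\Phi_x^\dagger)\le8t\,2^{2\delta Bn_0}$.
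3) For a family with row $j$, put $A_v=\sum_{x:\,C_j(x)=v}F_x^\dagger\bar P_xF_x$. Then

$$A_v\le2^{-0.6n_j}I,\qquad\sum_vA_v\le I,\qquad\sum_xF_x^\dagger P^a_xF_x\le2^{tn_0}I\ \text{ for every }a. \tag{7}$$

*Proof:* Work in the eigenspace of one class, compressing the measurements to it. Start with $M^0_x=I$. At step $s$, define

$$A^s_{j,v}=\sum_{x:\,C_j(x)=v}(M^{s-1}_x)^\dagger\bar P_xM^{s-1}_x,\qquad E^s_{j,v}=\mathbf 1[A^s_{j,v}>2^{-0.6n_j}].$$

Form $N^s_x$ from these projectors as in Theorem 3, and put $M^s_x=M^{s-1}_xN^s_x$.

For $A\ge0$, the map $N\mapsto N^\dagger AN$ is convex. Also $E^s_{j,v}$ commutes with $A^s_{j,v}$. Hence, by induction,

$$\sum_x(M^s_x)^\dagger\bar P_xM^s_x\le\frac1{BD}\sum_{j,v}E^s_{j,v}A^s_{j,v}E^s_{j,v}\le\sum_x(M^{s-1}_x)^\dagger\bar P_xM^{s-1}_x\le I.$$

It follows that $\sum_vE^s_{j,v}\le2^{0.6n_j}I$, so Theorem 3 applies at every step.

The family for step $s$ and row $j$ is $F_x=M^{s-1}_x(I-E^s_{j,C_j(x)})$. Telescoping gives $I=M^t_x+\frac1{BD}\sum_FF_x$. The first two bounds in (7) follow from the choice of $E^s_{j,v}$.

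For the third, note that $F_x$ is an average of products of at most $t$ projectors. Each product depends on $x$ through at most $tn_0$ bits. Grouping the $x$ by these bits gives the bound for each product, and convexity gives it for the average.

Next, remove from each $N^s_x$ its spectral part above $1-1/(CD)$, and let $\Theta_x$ be the ordered product of what remains. Then $\|\Theta_x\|\le e^{-t/(CD)}$. Put $\Phi_x=M^t_x-\Theta_x$. Its norm is at most 2, and its rank is at most the total rank removed. By (5), $\sum_x\operatorname{rank}\Phi_x$ is at most $t2^{2\delta Bn_0}$ times the dimension of the class.

Finally, take direct sums of the $\Theta_x$ and of the $\Phi_x$ over the classes, and extend each $F_x$ by zero. On each class $\rho$ is within a factor 2 of a scalar, which gives 1) and 2). ∎

*Remark 1:* The part $\Theta$ is negligible. The part $\Phi$ behaves like an outcome of only $2\delta Bn_0$ bits. Each part $F$ has a row of entropy rate at least 0.6, which is enough for that row to serve as the seed of a tag. □

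## VI. TAMPERING DETECTION

Fix $d$, and let $k=d\nu$ tend to infinity. Other message lengths are handled by padding. Let $\ell$ be a multiple of 10 nearest to $k^{c_0/40}$, and set

$$\delta=\frac1{20(d+1)},\qquad t=\ell^2,\qquad J=2^{\ell/10},\qquad N=\lceil\ell^{9/c_0}\rceil.$$

Let $n_0$ be the power of two in $[\ell^4,2\ell^4)$. Cut $X$ into $B$ blocks of $n_0$ bits, padding with zeros, and take its rows from Theorem 3. For large $k$ we have $CD\le\ell$ and $2\delta Bn_0=\nu/10+o(\nu)$.

The *inner code* is that of Theorem 1 with $N$-bit shares. Its error is $\varepsilon_0\le2^{-\ell^9}$. A *key* is a string $K=(\sigma,\tau,\varphi_A,\varphi_B)$, where $\sigma$ has $2\ell^8$ bits and the other entries lie in $GF(2^{\ell/10})$. Identify the keys with inner messages. Choose three further inner messages: a dummy $K_0$ and the two set aside in Lemma 1.

The encoder has four stages.

1) Generate $(X,Y)$ by (3).

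2) For each block $i$, choose a uniform seed $S_i$ of $8\ell^2$ bits. Assign disjoint $\ell$-bit pieces $h^{(j)}(S_i,Y)$ of $h(S_i,Y)$ to the rows $j$ of that block. With $h_\ell$ denoting the first $\ell$ bits of $h$, the tag of row $j$ is
$$T_j(X,S,Y)=h_\ell(C_j(X),Y)+h^{(j)}(S_i,Y).$$
Let $T$ be the concatenation of the tags. It is linear in $Y$.

3) Choose $\sigma=(\sigma_1,\sigma_2)\in GF(2^{\ell^8})^2$ uniformly. Let $G(\sigma)$ be the first $BD\ell$ bits of $(\sigma_2,\sigma_2\sigma_1,\sigma_2\sigma_1^2,\dots)$. As in [19], every nonempty parity of $G(\sigma)$ has bias at most $n2^{-\ell^8}$. Choose $Z_A,Z_B$ uniformly subject to
$$Z_A+Z_B=T(X,S,Y)+G(\sigma). \tag{8}$$

4) Choose $\tau$ uniformly. Read $(X,S,Z_A)$ and $(Y,Z_B)$ as polynomials, and let the fingerprints $\varphi_A,\varphi_B$ be their values at $\tau$. Let $(L,R)$ be an inner encoding of $K$.

The shares are $a=(X,S,Z_A,L)$ and $b=(Y,Z_B,R)$, padded to equal length with bits that the decoder ignores. Everything other than $X$ and $Y$ has $o(\nu)$ bits, so the rate tends to $d/(2d+6)$.

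The decoder receives $a'=(x,s',z_A,l)$ and $b'=(y,z_B,r)$, and decodes $(l,r)$ to $K'$. It outputs $\bot$ unless $K'$ is a key under which (8) and both fingerprints are correct. Otherwise it outputs the message determined by $(x,y)$.

Extend $\mathbb E_m$ and $\mathbb E_*$ by running stages 2–4, and put $\Omega=(S,Z_A,Z_B,K,L,R)$.

*Lemma 4:* For vector-valued functions $f(X,\Omega)$ and $g(Y,\Omega)$,

$$|(\mathbb E_m-\mathbb E_*)\langle f,g\rangle|\le2^{-\nu/8+o(\nu)}\sup\|f\|\,\sup\|g\|.$$

*Proof:* Define the *reference law* by taking $X,Y,S,Z_A,Z_B,K$ independent and uniform, with $(L,R)$ an inner encoding of $K$. Given $(X,Y)$, the density of the real $\Omega$ with respect to this law is

$$2^{\ell/5}\,\mathbf 1[\varphi_A\text{ correct}]\,\mathbf 1[\varphi_B\text{ correct}]\sum_{c\in\{0,1\}^{BD\ell}}(-1)^{c\cdot(Z_A+Z_B+T(X,S,Y)+G(\sigma))}. \tag{9}$$

Fix $\Omega$ and absorb the two indicators into $f$ and $g$. Apply Theorem 2 to each of the $2^{o(\nu)}$ terms. ∎

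Now fix an attack with a $J$-flat state. We decompose both measurements.

For each value of $L$, apply Theorem 4 to Alice's outcome $x$, with $(X,S,Z_A)$ uniform. The index set of the families does not depend on $L$. For a family $F$, put $\tilde P^a_{a'}=F_x^\dagger P^a_{a'}F_x$.

For each value of $R$, let $\bar Q_y$ be Bob's operator for the outcome $y$, averaged over uniform $(Y,Z_B)$. Put

$$k_B=N+\ell+n_0,\qquad\Pi_y=\mathbf 1[\bar Q_y>2^{-k_B}],\qquad\tilde Q^b_{b'}=(I-\Pi_y)Q^b_{b'}(I-\Pi_y).$$

Then $\sum_y\Pi_y\le2^{k_B}I$, and

$$\mathbb E_{Y,Z_B}\sum_{z_B,r}\tilde Q^b_{b'}\le2^{-k_B}I,\qquad\mathbb E_{Y,Z_B}\sum_{b'}\tilde Q^b_{b'}\le I,\qquad\sum_{b'}\tilde Q^b_{b'}\le2^{k_B+2}I. \tag{10}$$

The last bound holds for every $b$, because $(I-\Pi)Q(I-\Pi)\le2Q+2\Pi Q\Pi$.

Let $\mathcal E_j$ be the set of $(a',b')$ for which $K'$ is a key different from $K$, and the $j$th tag satisfies (8) under $K'$.

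*Lemma 5:* For large $k$, every $m$, and every family $F$ with row $j$,

$$\mathbb E_m\sum_{\mathcal E_j}\langle\tilde P^a_{a'}\otimes\tilde Q^b_{b'}\rangle\le2^{3-0.8\ell}.$$

The same bound holds for $\mathbb E_*$.

*Proof:* See Appendix C. ∎

We can now prove the **main result**.

*Theorem 5:* There is an absolute constant $\gamma>0$ such that, for every rate below 1/2 and all sufficiently large $k$, the above code with a suitable $d$ has at least that rate and is $2^{-k^\gamma}$-non-malleable against entangled adversaries. It can be constructed, encoded and decoded in time polynomial in $k$. In particular, the capacity is 1/2.

*Proof:* The rate and running time follow from the construction. By Lemma 3 we may assume that $\psi$ is $J$-flat, at a cost of $O(n2^{-\ell/10})$ in the error. For a mixture of states we use the corresponding mixture of distributions $\mathcal D$.

Let $\mathcal S$ be the event that $K'=K$ and that both $(X,S,Z_A)$ and $(Y,Z_B)$ are unchanged. Using the law $\mathbb E_*$, which involves no message, define

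$$\mathcal D(\mathsf{same})=\Pr\nolimits_*(\mathcal S),\qquad\mathcal D(m')=\Pr\nolimits_*(K'\neq K\text{ and the output is }m').$$

Give the remaining mass to $\bot$.

*The case $K'=K$.* On $\mathcal S$ the output is $m$. The conditional probability of $\mathcal S$ is $\langle f,g\rangle$, where

$$f=\bigoplus_l\big(P^a_{(X,S,Z_A,l)}\otimes I\big)\psi,\qquad g=\bigoplus_l\ \sum_{r:\,(l,r)\text{ decodes to }K}\big(I\otimes Q^b_{(Y,Z_B,r)}\big)\psi.$$

Their norms are at most 1 and $2^{N/2}$. By Lemma 4, $|\Pr_m(\mathcal S)-\Pr_*(\mathcal S)|\le2^{-\nu/8+o(\nu)}$.

If the decoder accepts with $K'=K$ outside $\mathcal S$, then one party has changed its string while preserving its value at $\tau$. Fix both strings and $K$. This is then a local event. By Lemma 1, replacing $(L,R)$ by an encoding of $K_0$ changes its probability by at most $8\varepsilon_0$. After the replacement, the original and tampered strings are independent of $\tau$. Such acceptance therefore has probability at most $2n2^{-\ell/10}+16\varepsilon_0$.

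*The case $K'\neq K$.* Fix a set of messages. Let $\mathcal E$ be the set of $(a',b')$ for which $K'\ne K$ and the output lies in this set. Note that $\mathcal E\subseteq\mathcal E_j$ for every $j$. For operator families $U=(U_x)$ and $V=(V_y)$, put

$$\Gamma(U,V)=\sum_{\mathcal E}\langle P^a_{a'}U_x\otimes Q^b_{b'}V_y\rangle.$$

The conditional probability of $\mathcal E$ is $\Gamma(I,I)$. By (6),

$$\Gamma(I,I)=\Gamma(\Theta,I)+\Gamma(\Phi,I)+\frac1{BD}\sum_F\big(\Gamma(F,\Pi)+\Gamma(F,I-\Pi)\big). \tag{11}$$

The last sum has total weight at most $tJ$. The Cauchy–Schwarz inequality gives

$$|\Gamma(U,V)|^2\le\sum_{\mathcal E}\langle U_x^\dagger P^a_{a'}U_x\otimes V_y^\dagger Q^b_{b'}V_y\rangle. \tag{12}$$

We treat the four kinds of terms in (11) in turn.

1) By (12) and Theorem 4, $|\Gamma(\Theta,I)|\le\sqrt2\,e^{-\ell}$.

2) We have $\Gamma(\Phi,I)=\langle f,g\rangle$, where
$$f=\bigoplus_{a'}(P^a_{a'}\otimes I)\psi,\qquad g=\bigoplus_{a'}\Big(\Phi_x\otimes\sum_{b':\,(a',b')\in\mathcal E}Q^b_{b'}\Big)\psi.$$
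The operator $\Phi_x$ depends on $a$ only through $L$, so $g$ is a function of $(Y,\Omega)$. Here $\|f\|\le1$, and Theorem 4 gives $\|g\|^2\le2^{\nu/10+o(\nu)}$. By Lemma 4, the two expectations of this term differ by at most $2^{-\nu/8+\nu/20+o(\nu)}$.

3) Put $O_{b'}=\sum_{a':\,(a',b')\in\mathcal E}P^a_{a'}F_x$. By (7) and the Cauchy–Schwarz inequality, $\|O_{b'}\|^2\le2^{tn_0}$. The term $\Gamma(F,\Pi)$ is the inner product of
$$\bigoplus_{b'}(I\otimes Q^b_{b'})\psi\qquad\text{and}\qquad\bigoplus_{b'}(O_{b'}\otimes\Pi_y)\psi.$$
The first has norm at most 1. The second is a function of $(X,\Omega)$, and has norm at most $2^{o(\nu)}$ because $\sum_y\Pi_y\le2^{k_B}I$. By Lemma 4, the two expectations differ by at most $2^{-\nu/8+o(\nu)}$, even after multiplication by $tJ$.

4) By (12) and Lemma 5, $\mathbb E|\Gamma(F,I-\Pi)|\le3\cdot2^{-0.4\ell}$ under either law. After multiplication by $tJ$, this is at most $3\ell^22^{-0.3\ell}$.

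All bounds are uniform in $m$ and in the chosen set of messages. For large $k$ their sum is at most $2^{-\ell/11}$. Thus $\gamma=c_0/50$ suffices. The matching upper bound on the rate is from [2]. ∎

*Remark 2:* The vector $g$ in term 2) can have exponentially large norm. A secrecy bound that merely tended to zero would be of no use there. As in [9], the exponential decay is what allows secrecy and detection to be combined. □

## VII. CONCLUSION

Two-share non-malleable coding of classical messages has capacity 1/2 against entangled adversaries, and explicit codes approach it. The proof splits an attack into parts that privacy amplification makes harmless and parts that polynomial tags reject.

The result is asymptotic, and its constants grow quickly as the rate approaches 1/2. We have not obtained error $2^{-\Omega(k)}$, and we have not treated quantum messages.

## APPENDIX A
## PROOF OF LEMMA 1

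For full measurements and $\kappa\notin\{K,K_0\}$, Definition 1 shows that the probability of decoding to $\kappa$ changes by at most $2\varepsilon_0$.

Let $M_\kappa(l,r)$ indicate that $(l,r)$ decodes to $\kappa$. We claim that one of the two messages set aside has a nonzero mixed difference

$$M_\kappa(l_1,r_1)-M_\kappa(l_1,r_0)-M_\kappa(l_0,r_1)+M_\kappa(l_0,r_0). \tag{13}$$

Otherwise each of the two matrices is a function of $l$ plus a function of $r$. Being zero-one valued, each then depends on one argument only. Their supports are nonempty and disjoint, so it is the same argument for both. The party holding that share can exchange the two messages. Then $\mathcal D$ must give each of them mass at least $1-\varepsilon_0$, which is impossible.

For 1), give Alice two strategies. In one she always outputs $l_0$. In the other she outputs $l_1$ if her submeasurement yields an outcome, and $l_0$ otherwise. Do the same for Bob. The alternating sum of the four probabilities of decoding to $\kappa$ equals the nonzero integer (13) times the probability that both obtain an outcome. This gives the bound $8\varepsilon_0$.

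For 2), let each party output a fixed string when it obtains no outcome. The probability of decoding to $\kappa$ is then the desired probability plus three terms, in each of which at least one output is fixed. Each of these is the probability of a conjunction of two local events, so 1) applies to it. The total change is at most $2\varepsilon_0+24\varepsilon_0$. ∎

## APPENDIX B
## PROOF OF THEOREM 3

### A. Information Densities

Notation introduced here is local to this appendix. Let $X$ be classical and $\mathsf Q$ quantum, with joint state $\bigoplus_x\omega_x$ and every $\omega_x$ positive definite. For a function $W$ of $X$, let $\omega_W$ be the sum of the $\omega_x$ over a level set of $W$. We regard it as a matrix-valued function of $x$. Give such functions the inner product

$$\langle F,G\rangle=\sum_x\operatorname{tr}(G_x\omega_xF_x^\dagger).$$

For a $w$-bit function $U$ of $X$, define

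$$\iota(U|W)=\log\omega_W-\log\omega_{UW}.$$

Unmarked sums below run over the attained values of $(U,W)$. On the corresponding direct sum of Hilbert–Schmidt spaces, consider the positive operator $\Delta(M)=\omega_WM\omega_{UW}^{-1}$ and the unit vector $\xi=\bigoplus\omega_{UW}^{1/2}$. Let $\Lambda$ have the spectral law of $\log\Delta$ in $\xi$. This is the Nussbaum–Szkoła variable [20]. Direct computation, using $\omega_{UW}\le\omega_W$ for the last bound, gives

$$\mathbb E\Lambda=H(U|W\mathsf Q),\quad\mathbb E\Lambda^2=\|\iota(U|W)\|^2,\quad\mathbb E2^{\Lambda}\le2^w,\quad\mathbb E2^{-\Lambda}\le1. \tag{14}$$

Thus $\Lambda$ is within $O(1)$, in mean square, of its truncation to $[0,w]$.

Following the variational method of [21], assign to a matrix-valued function $K$ of $(U,W)$ the cost

$$\|I-K\|^2+2^{-z}\sum\operatorname{tr}(K^\dagger\omega_WK). \tag{15}$$

With $M=K\omega_{UW}^{1/2}$, this is $\|\xi-M\|^2+2^{-z}\langle M,\Delta M\rangle$ in Hilbert–Schmidt terms. The minimizer $K^z$ corresponds to $M=(1+2^{-z}\Delta)^{-1}\xi$. The minimum is

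$$q_z(U|W)=\mathbb E\,(1+2^{z-\Lambda})^{-1}.$$

In particular,

$$(I-K^z)\omega_{UW}=2^{-z}\omega_WK^z,\qquad\|I-K^z\|^2\le q_z\le2^{w-z},\qquad\|K^z\|^2\le1-q_z\le2^z. \tag{16}$$

The scalar identity $s=\int_{\mathbb R}[(1+2^{z-s})^{-1}-(1+2^z)^{-1}]\,dz$ gives

$$H(U|W\mathsf Q)=\int\Big(q_z-\frac1{1+2^z}\Big)dz,\qquad\iota(U|W)=\int\Big(I-K^z-\frac I{1+2^z}\Big)dz. \tag{17}$$

The first lemma is a stability form of data processing, of the kind studied in [22].

*Lemma 6:* If $W$ is a function of $W'$, then

$$\|\iota(U|W)-\iota(U|W')\|\le\sqrt{w\,\big(H(U|W\mathsf Q)-H(U|W'\mathsf Q)\big)}+12.$$

*Proof:* Let $K^z$ and $K'^z$ be the two minimizers. The function $K^z$ is admissible for $(U,W')$, with cost at most $q_z(U|W)$. The quadratic part of (15) dominates $\|K\|^2$, so

$$\|K^z-K'^z\|^2\le q_z(U|W)-q_z(U|W').$$

Now use (17). On $[0,w]$, apply the Cauchy–Schwarz inequality. Outside $[0,w]$, (16) bounds the integral of $\|K^z-K'^z\|$ by $4\int_0^\infty2^{-z/2}dz<12$. ∎

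*Lemma 7:* For a uniformly random linear map $g$ from $w$ bits to $w/2$ bits,

$$\mathbb E_gH(gU|W\mathsf Q)\ge H(U|W\mathsf Q)-\frac{\|\iota(U|W)\|^2}{2w}-O(\log w).$$

*Proof:* Let $z'=z+4\log w\le w/2$. Let $K'$ be the minimizer for $(gU,W)$ at $z$, and $K$ the minimizer for $(U,W)$ at $z'$.

Put $P=\mathbf 1[K'K'^\dagger>w^{-2}]$, with $P=0$ at unattained values of $(gU,W)$. A minimum cost is at most 1, so

$$\sum_{y,W}\operatorname{tr}(P_{y,W}\,\omega_W)\le w^22^z,$$

where $y$ ranges over the $w/2$-bit strings. Also $(I-P)K'$ has operator norm at most $1/w$. Hence

$$1-q_z(gU|W)\le2\operatorname{Re}\langle K',I\rangle-\|K'\|^2\le\|P\|^2+2/w. \tag{18}$$

Put $\bar P_W=2^{-w/2}\sum_yP_{y,W}$, and write

$$\|P\|^2=\langle P,K\rangle+\langle\bar P,I-K\rangle+\langle P-\bar P,I-K\rangle.$$

The first term has modulus at most $(\|P\|^2+\|K\|^2)/2$. The second has modulus at most $\|\bar P\|\le(w^22^{z-w/2})^{1/2}\le1/w$. By (16), the third equals

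$$2^{-z'}\sum_{y,W}\operatorname{tr}(P_{y,W}\,\omega_WV_{y,W}),\qquad V_{y,W}=\sum_u\big(\mathbf 1[gu=y]-2^{-w/2}\big)K_{u,W}.$$

Distinct inputs collide under $g$ with probability $2^{-w/2}$, so the cross terms cancel in expectation and

$$\mathbb E_g\sum_{y,W}\operatorname{tr}(V^\dagger\omega_WV)\le\sum\operatorname{tr}(K^\dagger\omega_WK)\le2^{z'}.$$

By the Cauchy–Schwarz inequality, the third term has mean modulus at most $1/w$. Therefore $\mathbb E_g\|P\|^2\le\|K\|^2+4/w$. With (16) and (18), this gives

$$\mathbb E_g\,q_z(gU|W)\ge q_{z+4\log w}(U|W)-6/w.$$

For any $w'\ge0$, the integral $\int_0^{w'}q_z\,dz$ is within 2 of the mean of $\Lambda$ truncated to $[0,w']$. Integrating the last inequality shows that $\mathbb E_gH(gU|W\mathsf Q)$ is at least the mean of $\Lambda$ truncated to $[0,w/2]$, less $O(\log w)$. That truncation is pointwise at least $\Lambda-\Lambda^2/(2w)$. Now apply (14). ∎

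### B. One Condensing Step

Consider a string $(A,A')$ whose halves each consist of $p$ symbols of $w$ bits, indexed from 0. Choose a multiset $\mathcal T\subseteq\{0,\dots,p-1\}$ of size $O(\log p)$ on which every nontrivial character of $\mathbb Z_p$ has mean of modulus at most 1/2. Such a multiset can be found deterministically in time polynomial in $p$ [23].

The *children* of the string are:

1) The halves $A$ and $A'$.
2) The strings $(A_i+A'_{i+e})_i$ and $(A'_i+A_{i-e})_i$, for $e\in\{s,s-p\}$ and $s\in\mathcal T$. Symbols outside the index range are zero.
3) The strings $(gA_i)_i$, for every linear map $g$ from $w$ bits to $w/2$ bits.

The *entropy rate* of a string $V$ is $H(V|\mathsf Q)/|V|$. Put $\epsilon=\delta/200$. Call $V$ *covered* if there are projectors $E_v$ with $\sum_vE_v\le2^{0.6|V|}I$ and $\|I-E_V\|^2\le\epsilon$.

*Lemma 8:* Let $w\ge w_0(\delta)$. If $(A,A')$ has entropy rate $\mu\ge\delta$ and $A$ is covered, then some child has entropy rate greater than $\mu+\epsilon$.

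*Proof:* Suppose not. Children of the first kind show that $H(A|A'\mathsf Q)$ and $H(A'|A\mathsf Q)$ are both at least $(\mu-\epsilon)pw$. Put

$$\mu'=\frac{H(A|A'\mathsf Q)}{pw},\qquad\alpha_i=\frac{\iota(A_i|A_{<i}A')}w,\qquad\alpha'_i=\frac{\iota(A'_i|A'_{<i}A)}w.$$

We first show that the $\alpha_i$ are nearly equal. Fix $e$. For each $i$ with $0\le i+e<p$, let

$$h_i=H(A_i+A'_{i+e}\mid A_{<i}A'_{<i+e}\mathsf Q).$$

Conditioning further on all of $A'$ lowers this to $H(A_i|A_{<i}A'\mathsf Q)$. Call the decrease $\eta_i$. Conditioning instead on all of $A$ lowers it to $H(A'_{i+e}|A'_{<i+e}A\mathsf Q)$. Call that decrease $\eta'_i$.

By the chain rule, the two children for $e$ have entropies at least $H(A|A'\mathsf Q)+\sum_i\eta_i$ and $H(A'|A\mathsf Q)+\sum_i\eta'_i$. Both sums are therefore at most $2\epsilon pw$. Two applications of Lemma 6 give

$$\|\alpha_i-\alpha'_{i+e}\|\le\sqrt{\eta_i/w}+\sqrt{\eta'_i/w}+24/w.$$

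Combining $e=s$ with $e=s-p$, we obtain

$$\mathbb E_{i,\,s\in\mathcal T}\|\alpha_i-\alpha'_{(i+s)\bmod p}\|^2\le24\epsilon+O(w^{-2}).$$

By the choice of $\mathcal T$, the correlation of the centered sequences is at most half the product of their standard deviations. Writing $\bar\alpha=\mathbb E_i\alpha_i$, it follows that

$$\mathbb E_i\|\alpha_i-\bar\alpha\|^2\le48\epsilon+O(w^{-2}). \tag{19}$$

We next bound $\bar\alpha$. Telescoping gives $\bar\alpha=\iota(A|A')/(pw)$. Let $\Lambda$ be the variable for $A$ given $A'$. Using the covering projectors in (15) at $z=2pw/3$ gives

$$\Pr(\Lambda>2pw/3)\le2q_z\le2\epsilon+O(1/w).$$

By (14), $\|\bar\alpha\|^2\le\frac23\mu'+2\epsilon+O(1/w)$. With (19),

$$\mathbb E_i\|\alpha_i\|^2\le\tfrac23\mu'+50\epsilon+O(1/w).$$

Finally, a child of the third kind has entropy at least $\sum_iH(gA_i|A_{<i}A'\mathsf Q)$. By Lemma 7, its entropy rate, averaged over $g$, is at least

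$$2\mu'-\mathbb E_i\|\alpha_i\|^2-O\Big(\frac{\log w}w\Big)\ge\frac43(\mu-\epsilon)-50\epsilon-O\Big(\frac{\log w}w\Big).$$

Since $\mu\ge200\epsilon$, this exceeds $\mu+\epsilon$ for large $w$, a contradiction. ∎

### C. Construction of the Rows

Take $w_0$ to be a power of two. Read a block as symbols of $w_02^{\lceil1/\epsilon\rceil}$ bits, and form its tree of descendants to depth $\lceil1/\epsilon\rceil$. The nodes of this tree are the rows.

The depth and symbol widths are constants. Each node has $O(\log n_0)$ children, and each step shortens a string by a factor of at most 4. This gives the stated number and lengths of the rows. If all rows of a block are covered, the block has entropy rate below $\delta$. Otherwise Lemma 8 would lead to a row of entropy rate above 1.

Choose $C\ge1/(\epsilon\delta)$, and assume that the sum in (5) is nonzero. Take $\omega_x$ proportional to $\mathbf 1[N_x>1-1/(CD)]$, with a common normalization. Then

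$$\frac1{BD}\sum_j\|I-E_{j,C_j(X)}\|^2=\sum_x\operatorname{tr}\big((I-N_x)\omega_x\big)<\frac1{CD}.$$

This strict inequality survives a small perturbation that makes every $\omega_x$ positive definite. By Markov's inequality, at most $\delta B$ blocks have an uncovered row. Subadditivity then gives $H(X|\mathsf Q)\le2\delta Bn_0$. Letting the perturbation vanish,

$$\log\sum_x\operatorname{rank}\omega_x=H(X\mathsf Q)\le2\delta Bn_0+\log\dim\mathcal H.$$

This is (5). ∎

## APPENDIX C
## PROOF OF LEMMA 5

Let $i$ be the block of row $j$. Membership in $\mathcal E_j$ depends on $a'$ only through $l$ and

$$o=(C_j(x),\,s'_i,\,z_{A,j}).$$

There are $2^{O(\ell^4)}$ values of $o$. Group Alice's outcomes by $(l,o)$. By (7) and (10), the sum in the lemma is then an inner product of two vectors as in Lemma 4, each of norm at most $2^{o(\nu)}$. We may therefore replace $\mathbb E_m$ by $\mathbb E_*$, at a cost of $2^{-\nu/8+o(\nu)}$.

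Both the sum in the lemma and the character sum in (9) are nonnegative. We may thus drop the fingerprint indicators from (9). This leaves the upper bound $2^{\ell/5}\sum_c\Xi_c$, where, under the reference law,

$$\Xi_c=\mathbb E\Big[(-1)^{c\cdot(Z_A+Z_B+T(X,S,Y)+G(\sigma))}\sum_{\mathcal E_j}\langle\tilde P^a_{a'}\otimes\tilde Q^b_{b'}\rangle\Big].$$

Let $|c|$ be the number of blocks on whose tags $c$ is nonzero. For an operator $Q$ of Bob, write $\beta(Q)=\operatorname{tr}_{\rm Bob}[(I\otimes Q)|\psi\rangle\langle\psi|]$. This map is positive, and $\beta(I)=\rho$.

*1) The term $c=0$.* Fix $K,L,R$. The two parties' remaining inputs are independent, so their operators can be averaged separately. Expand the indicator of the $j$th tag equation as an average of $2^\ell$ characters, indexed by $e$. By (7) and (10), the trivial character contributes at most $2^{-\ell}$.

For $e\neq0$, fix the value of $s'_i$. Apply Lemma 2 with a uniform seed $v\in\{0,1\}^{n_j}$, with $q=(r,z_{B,j})$, and with

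$$\chi(v,y)=(-1)^{e\cdot(h_\ell(v,y)+h^{(j)}(s'_i,y))}.$$

Take $\beta_{y,q}$ to be the image under $\beta$ of Bob's averaged operator for $(y,q)$. By (10), we may take $\theta=2^{-k_B}$.

For fixed $q$, the remaining signs and the conditions on $K'$ depend only on Alice's outcome. Let $A_{v,q}$ be $2^{n_j}$ times the resulting signed sum of her averaged operators with $C_j(x)=v$. Then $-A_v\le2^{-n_j}A_{v,q}\le A_v$. Hence $2^{-n_j}A_{v,q}=A_v^{1/2}OA_v^{1/2}$ for a Hermitian contraction $O$, and (7) gives

$$A_{v,q}^2\le2^{1.4n_j}A_v,\qquad\mathbb E_v\sum_q\operatorname{tr}(A_{v,q}^2\beta_q)\le2^{0.4n_j}.$$

Use (2) and sum over $s'_i$. The term for each nontrivial character is at most

$$2^{8\ell^2}\Big(2^{0.4n_j}\big(n2^{-n_j/2}+2^{-n_0}\big)\Big)^{1/2}\le2^{-\ell},$$

since $n_j\ge\ell^4/C$. Thus $\Xi_0\le2^{1-\ell}$.

*2) The terms $|c|>\ell^5$.* Fix $K,L,R,X,Z_A$ and the value of $o$. Apply Lemma 2 with seed $S$,$$\chi(S,Y)=(-1)^{c\cdot T(X,S,Y)},$$

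and Bob's *input* $Y$ in the role of $y$. The seeds of different blocks are independent, so (2) allows $\varepsilon=(n2^{-4\ell^2})^{|c|}$.

Let $q$ consist of $Z_B$, $r$ and the $\ell$-bit string $z_{B,j}+T_j(x,s',y)$. Once $o$ is fixed, this string is a function of Bob's outcome. Let $\beta_{Y,q}$ be the image under $\beta$ of the corresponding sum of his operators, multiplied by the probability of the input $(Y,Z_B)$. By (10), the total trace is at most 1, and we may take $\theta$ with

$$|\mathcal Q|\theta\le2^{N+\ell+k_B+2-|Y|}\le2^{-k/2}.$$

Let $A_{S,q}$ be the sum of Alice's operators with the given $o$ that lead to $\mathcal E_j$, multiplied by the remaining sign. Its norm is at most $2^{tn_0}$. Summing over $o$ gives

$$|\Xi_c|\le2^{O(\ell^6)}\Big((n2^{-4\ell^2})^{|c|/2}+2^{-k/4}\Big).$$

There are at most $(n2^{\ell^2})^u$ vectors with $|c|=u$, and $2^{o(k)}$ vectors altogether. These terms therefore sum to at most

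$$2^{O(\ell^6)}\big(2^{-\ell^7/2}+2^{-k/5}\big)\le2^{-\ell}.$$

*3) The terms $1\le|c|\le\ell^5$.* The factor $(-1)^{c\cdot G(\sigma)}$ depends only on $K$, and we set it aside. Fix $K,X,S,Z_A$, the value of $o$, a key $\kappa\ne K$, and the value of the bit $c\cdot(Z_A+Z_B+T(X,S,Y))$.

Alice's operators with the given $o$, divided by $2^{tn_0}$, form a submeasurement with input $L$ and outcome $l$.

For Bob, keep the inputs that give the fixed bit and the outcomes that satisfy the $j$th tag equation under $\kappa$. Replace all other operators by zero, and average over uniform $(Y,Z_B)$. By the middle bound in (10), this is a submeasurement with input $R$ and outcome $r$.

Neither submeasurement depends on $K$. By Lemma 1, replacing $(L,R)$ by an encoding of $K_0$ changes $\Xi_c$ by at most $2^{O(\ell^8)}\varepsilon_0$, after summing over $o$, $\kappa$ and the bit. The resulting expression has the form

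$$\mathbb E_K\,(-1)^{c\cdot G(\sigma)}\sum_{\kappa\ne K}w_\kappa.$$

The numbers $w_\kappa$ do not depend on $K$, and the averaged bounds in (7) and (10) give $\sum_\kappa|w_\kappa|\le1$. Restoring the term $\kappa=K$ costs at most $2^{-|K|}$. What remains is bounded by the bias of $G$. Hence

$$|\Xi_c|\le2^{O(\ell^8)-\ell^9}+2^{-2\ell^8}+n2^{-\ell^8}.$$

There are at most $2^{2\ell^7}$ such vectors $c$, so these terms sum to at most $2^{-\ell}$.

Altogether $\sum_c\Xi_c\le2^{2-\ell}$, which proves the lemma. ∎
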